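\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\IE{{\mathbb E}}
\def\IP{{\mathbb P}}
\def\IR{{\mathbb R}}
\def\IZ{{\mathbb Z}}
\def\cE{{\cal E}}
\def\o{\omega}
\def\sgn{{\rm sgn}}

\begin{document}

\begin{center}
{\bf ON THE ROUGHNESS OF DOMAIN WALLS \\ IN THE POISSONIAN ISING FERROMAGNET}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the Ising ferromagnet whose spins sit at the points of a Poisson cloud in $\IR^d$ and interact through a smooth coupling, possibly of finite range. Dobrushin boundary conditions on a box of size $L$ force a domain wall. We prove that at zero temperature this wall is rough when $d\le 4$. Up to a logarithmic factor, a horizontal slab of unit thickness in the bulk carries on average at most a fraction $L^{-(5-d)/5}$ of it. In dimension three the exponent is $2/5$, and simulations suggest a true value close to $0.41$. For couplings with a power-law tail the wall is also delocalized in the marginal dimension $d=5$. In dimension three we further show that rigidity fails at every positive temperature, on average over the intensity of the cloud. The proofs rest on deconcentration by gentle expansions of the Poisson cloud, a method introduced by Sznitman for the spectral gap of the Kac-Luttinger model.
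\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

This article concerns the interface between the two phases of a disordered ferromagnet. For the pure Ising model on $\IZ^3$, Dobrushin \cite{Do} proved that the interface is rigid at low temperature. Quenched disorder is expected to destroy rigidity. According to \cite{HH}, \cite{Fi}, in the absence of lattice pinning the ground state wall in a box of size $L$ in $\IR^d$ should wander to a height $L^\zeta$, with $\zeta>0$ when $d\le 4$, the dimension $d=5$ being marginal. Simulations give $\zeta\approx 0.41$ for $d=3$ and $\zeta\approx 0.22$ for $d=4$, see \cite{Mi}. To our knowledge, no power-law lower bound has been proved for the wall of any Ising model with $d\ge3$. The existing delocalization theorems concern effective models, in which the wall is the graph of a function, see \cite{BK} and especially \cite{DEHP}. For the Ising model on $\IZ^d$, $d\ge4$, with weak disorder, the lattice pins the wall, see \cite{BGP}. We settle the roughness question for the amorphous ferromagnet, where the disorder lies in the positions of the spins.

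\medskip
Here are the model and the results. Let $d\ge2$, and let $\o$ be a Poisson cloud of intensity $\nu>0$ on $\IR^d$, with law $\IP$. The coupling is an even $C^2$ function $J:\IR^d\to[0,1]$ such that, for some $C_0>0$, $b\ge0$, and all $z$,
\begin{align}
&J(z)\le C_0(1+|z|)^{-d-2},\label{0.1}\\
&|z|\,|\nabla J(z)|+|z|^2|\nabla^2J(z)|\le C_0\,J(z)\big(1+\log(1/J(z))\big)^b,\label{0.2}
\end{align}
where the right member of (\ref{0.2}) is read as $0$ when $J(z)=0$. Examples are the finite range coupling $\exp\{-1/(1-|z|^2)\}1_{\{|z|<1\}}$ (with $b=4$), the couplings $e^{-|z|^2}$ and $\exp\{-(1+|z|^2)^{1/2}\}$ (with $b=2$), and $(1+|z|^2)^{-s/2}$ for $s\ge d+2$ (with $b=0$).

We write $x=(\bar x,x_d)$ for a point of $\IR^d$, and set $\Lambda=(-L,L)^d$. A spin configuration $\sigma:\o\to\{-1,1\}$ is {\it admissible} if $\sigma_x=\sgn(x_d)$ for all $x\in\o\setminus\Lambda$, with $\sgn(0)=1$. Its energy is
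\begin{equation}\label{0.3}
H(\sigma)=\sum_{\{x,y\}\subseteq\o,\ \{x,y\}\cap\Lambda\ne\emptyset}J(x-y)\,1\{\sigma_x\ne\sigma_y\}.
\end{equation}
We denote by $\cE(\o)$ the minimum of $H$ over admissible configurations, and call the minimizers {\it ground states}. A pair with opposite spins is said to be {\it broken}, and the broken pairs make up the wall. The amount of wall in a set $A$ is measured by
\begin{equation}\label{0.4}
W_\sigma(A)=\sum_{x\in\o\cap A}\ \sum_{y\in\o}J(x-y)\,1\{\sigma_x\ne\sigma_y\},\qquad W(A)=\max_{\sigma\ {\rm ground\ state}}W_\sigma(A).
\end{equation}
We observe the wall above the central square $B=[-\frac L2,\frac L2)^{d-1}$, in the slabs $S_h=B\times[h-\frac12,h+\frac12]$. A rigid wall would put an amount of order $L^{d-1}$ in one of them.

Our main result, Theorem \ref{T4.1}, states that for $2\le d\le4$ and large $L$,
\begin{equation}\label{0.5}
\sup_{|h|\le L/2}\ L^{-(d-1)}\,\IE[W(S_h)]\le C\,L^{-(5-d)/5}(\log L)^{b+1}.
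\end{equation}
When $d=5$ and $b=0$, Theorem \ref{T5.2} gives the bound $C(\log\log L)^{-1/5}$ instead. On the other hand, the whole wall above $B$ is at least of order $L^{d-1}$, provided $J$ is positive everywhere, or $J(0)>0$ and $\nu$ is large. We deduce in Theorem \ref{T6.2} that in these cases, for $2\le d\le4$,
\begin{equation}\label{0.6}
\begin{array}{l}
\mbox{if $h_L=o\big(L^{(5-d)/5}(\log L)^{-b-1}\big)$, then the fraction of the wall above $B$}\\
\mbox{that lies at heights in $[-h_L,h_L]$ tends to $0$ in probability.}
\end{array}
\end{equation}
Unlike on the lattice, roughness in dimension four thus holds however large $\nu$ is, that is, however weak the relative fluctuations of the density are. Finally, Theorem \ref{T7.1} treats $d=3$ at an arbitrary positive temperature. It shows that the excess energy of the Dobrushin state over the plus state in $S_h$ is $o(L^2)$, on average over any compact interval of intensities.

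\medskip
The closest earlier work is that of Dembin, Elboim, Hadas and Peled \cite{DEHP}, on height functions with quadratic elastic energy in a smoothed white noise environment. They show that, in expectation, a positive fraction of the surface exceeds the height $cL^{(5-d)/5}$ when $d=3,4$, and the height $c(\log\log L)^{1/5}$ when $d=5$. They also prove upper bounds, which we do not. Their analysis relies on an exact identity for the effect of a shear on a quadratic energy. No such identity holds for (\ref{0.3}), and the wall may have overhangs. Moreover, (\ref{0.5}) bounds the wall at each single height, which is why (\ref{0.6}) applies to all but a vanishing fraction of it.

\medskip
The method comes from Sznitman's work on the Kac-Luttinger model \cite{Sz}. In Theorem 6.2 of that reference, the Poisson cloud is expanded by a ratio so close to $1$ that probabilities change by a bounded factor. The expansion dilutes the cloud and lowers a Dirichlet eigenvalue in a controlled way, so that the law of this eigenvalue cannot be concentrated. Here expansion lowers the ground state energy, and we use it in two ways. Both involve the mean cost $m(x)$ of inserting a spin at $x$, which dominates the mean density of the wall (Lemma \ref{L1.2}).

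First, we expand the whole cloud by a homothety. Its effect can be computed from the change of law or from the change of the couplings. Comparing the two shows that the total mass of $m$ is of surface order (Proposition \ref{P2.1}).

Second, we expand a single slab of thickness $t$ at height $h$, by a ratio $1+u$. This hardly changes probabilities as long as $u^2tL^{d-1}$ is small. The mean energy then drops by about $u$ times the mass of $m$ in the slab. However, the diluted slab can be carried to the heights $h\pm t$ by a flow that preserves volume, at an average cost of order $t^2L^{d-3}$ (Proposition \ref{P3.1}). Hence the drop cannot be much larger at height $h$ than on average at $h\pm t$. Applied on all dyadic scales $t$, this forces $m$ to spread over $L^{(5-d)/5}$ heights.

Several ingredients are borrowed from elsewhere. The comparison of a volume fluctuation with an elastic cost is the Imry-Ma argument, made rigorous in \cite{AW}, quantified in \cite{DHP}, and applied to surfaces in \cite{BK}, \cite{DEHP}. The use of many scales in the marginal dimension also follows \cite{DHP}, \cite{DEHP}. Averaging two opposite deformations to cancel first order terms goes back to \cite{Pf}. Volume preserving maps of a Poisson cloud are used in first-passage percolation in \cite{BD}, and inexpensive perturbations as a general source of fluctuation bounds are the subject of \cite{Ch}.

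\medskip
The article is laid out as follows. Section 1 contains notation and three preliminary lemmas. Section 2 deals with the homothety, and Section 3 with the displacement of a diluted slab. Section 4 proves (\ref{0.5}), Section 5 treats the marginal case, and Section 6 derives (\ref{0.6}). Section 7 is devoted to positive temperature.

The letters $c,C$ denote positive constants that may vary from line to line. They depend on $d$, $J$ and $\nu$, and can be chosen uniformly for $\nu$ in compact subsets of $(0,\infty)$. The same holds for the threshold implicit in the words ``for large $L$''.

\section{Set-up and preliminary facts}

This section bounds the energy that a ground state can store in a cube, relates the wall to the cost of inserting a spin, and records how the Poisson law responds to a dilution. We use the Laplace functional, the mapping theorem, and the Mecke formula, see Chapters 3 to 5 of \cite{LP}. For a Poisson cloud with intensity function $\nu(\cdot)$ and a non-negative or integrable $f$, the Mecke formula reads
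\begin{equation}\label{1.1}
\IE\Big[\sum_{x\in\o}f(x,\o)\Big]=\int\IE[f(x,\o\cup\{x\})]\,\nu(x)\,dx.
\end{equation}
We set
\[
\kappa(z)=(1+|z|)^{-d-1},\qquad J^*(z)=|z|\,|\nabla J(z)|+|z|^2|\nabla^2J(z)|.
\]
We only consider locally finite clouds with $\sum_{y\in\o}\kappa(y)<\infty$, a condition that holds almost surely. We write $\Sigma_x=\sum_{y\in\o,\,y\ne x}J(x-y)$. For fixed $x$, this variable has moments of all orders, which do not depend on $x$. The variable $\cE\le\sum_{x\in\o\cap\Lambda}\Sigma_x$ is square integrable.

Assumption (\ref{0.2}) enters through the inequality
\begin{equation}\label{1.2}
J^*\le C(\log R)^b\,J+CR^{-1}\kappa,\quad\mbox{for all }R\ge2.
\end{equation}
To see this, let $\gamma=1/(d+2)$, so that $J^{1-\gamma}\le C\kappa$ by (\ref{0.1}). Where $J\ge R^{-2/\gamma}$, (\ref{0.2}) gives $J^*\le C(\log R)^bJ$. Elsewhere it gives $J^*\le CJ^{1-\gamma/2}\le CR^{-1}J^{1-\gamma}$. With $R=2$ we obtain in particular $J^*\le C\kappa$.

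For a cube $U=z_0+(-R,R)^d\subseteq\Lambda$ with $R\ge2$, we define
\begin{equation}\label{1.3}
K_U(\o)=(\log R)^b\sum_{x\in\o\cap U}\ \sum_{y\in\o\setminus U}J(x-y)+R^{-1}\sum_{x\in\o\cap U}\ \sum_{y\in\o,\,y\ne x}\kappa(x-y).
\end{equation}

\begin{lemma}\label{L1.1}
For every ground state, the sum of $J^*(x-y)$ over the broken pairs that meet $U$ is at most $CK_U(\o)$. For a Poisson cloud with intensity at most $2\nu$,
\begin{equation}\label{1.4}
\IE[K_U]\le CR^{d-1}(\log R)^b.
\end{equation}
\end{lemma}

\begin{proof}
Setting all spins in $U$ equal to $1$ cannot lower the energy of a ground state. This operation does not affect the pairs outside $U$, and leaves no broken pair inside $U$. So in a ground state the sum of $J$ over the broken pairs meeting $U$ is at most the first double sum in (\ref{1.3}). The first claim now follows from (\ref{1.2}). For the second, we use (\ref{1.1}), the integrability of $\kappa$, and
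\[
\int_U\int_{U^c}J(x-y)\,dy\,dx\le CR^{d-1}\int|z|\,J(z)\,dz\le CR^{d-1}.\qedhere
\]
\end{proof}

For a function $F$ of the cloud we write $D_xF(\o)=F(\o\cup\{x\})-F(\o)$. The {\it mean insertion cost} is
\begin{equation}\label{1.5}
m(x)=\IE[D_x\cE],\quad x\in\Lambda.
\end{equation}

\begin{lemma}\label{L1.2}
The function $\cE$ is non-decreasing in $\o$, and $0\le D_x\cE\le\Sigma_x$ for $x\in\Lambda$. For every Borel set $A\subseteq\Lambda$,
\begin{equation}\label{1.6}
\IE[W(A)]\le\nu\int_Am(x)\,dx.
\end{equation}
\end{lemma}

\begin{proof}
The restriction of an admissible configuration to a smaller cloud is admissible and has no larger energy. This gives the monotonicity. Extending a ground state of $\o$ by an arbitrary spin at $x$ gives $D_x\cE\le\Sigma_x$. If $\sigma$ is a ground state of $\o$ and $x\in\o\cap\Lambda$, then restricting $\sigma$ to $\o\setminus\{x\}$ shows that
\[
\sum_{y\in\o}J(x-y)1\{\sigma_x\ne\sigma_y\}\le\cE(\o)-\cE(\o\setminus\{x\}).
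\]
The right member does not involve $\sigma$. We sum over $x\in\o\cap A$ and apply (\ref{1.1}).
\end{proof}

We call {\it dilution} a measurable function $\psi:\IR^d\to[-\frac12,\frac12]$ vanishing outside $\Lambda$. Negative values will only be needed in Sections 5 and 7. We write $\IP_\psi$, $\IE_\psi$ for the law and expectation of the Poisson cloud with intensity $\nu(1-\psi)$. The density of $\IP_\psi$ with respect to $\IP$ is
\begin{equation}\label{1.7}
\varrho_\psi(\o)=e^{\nu\int\psi}\prod_{x\in\o}(1-\psi(x)),\quad\mbox{and we set}\quad\bar\varrho_\psi=\int_0^1\varrho_{r\psi}\,dr.
\end{equation}
By the Laplace functional, for real $p$ and dilutions $\psi,\psi'$,
\begin{equation}\label{1.8}
\IE[\varrho_\psi^{\,p}]=\exp\Big\{\nu\int\big((1-\psi)^p-1+p\psi\big)\Big\},\qquad\IE[\varrho_\psi\varrho_{\psi'}]=\exp\Big\{\nu\int\psi\psi'\Big\}.
\end{equation}

\begin{lemma}\label{L1.3}
For $F\in L^2(\IP)$ and any dilution $\psi$,
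\begin{equation}\label{1.9}
\IE[F]-\IE_\psi[F]=\nu\int\psi(x)\,\IE[\bar\varrho_\psi\,D_xF]\,dx.
\end{equation}
\end{lemma}

\begin{proof}
For $0\le r\le1$ one has
\[
\partial_r\varrho_{r\psi}=\varrho_{r\psi}\Big(\nu\int\psi-\sum_{x\in\o}\frac{\psi(x)}{1-r\psi(x)}\Big).
\]
This is bounded, uniformly in $r$, by a multiple of the square integrable variable $2^{|\o\cap\Lambda|}$. We may therefore differentiate $\IE[\varrho_{r\psi}F]$ under the expectation. By (\ref{1.1}) for $\IP_{r\psi}$, the derivative equals $-\nu\int\psi(x)\IE_{r\psi}[D_xF]\,dx$. Integration over $r$ yields (\ref{1.9}).
\end{proof}

\section{The total insertion cost via a gentle expansion}

The trivial bound $m\le C$ only shows that the mass of $m$ is at most of volume order. We now show that it is of surface order. As in the proof of Theorem 6.2 of \cite{Sz}, we compare the cloud with its image under a homothety of ratio close to $1$.

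\begin{proposition}\label{P2.1}
For $L\ge2$,
\begin{equation}\label{2.1}
\nu\int_\Lambda m(x)\,dx\le CL^{d-1}(\log L)^b.
\end{equation}
\end{proposition}

\begin{proof}
Let $1<\lambda\le2^{1/d}$ and $\tilde\o=\lambda\o$. This is a Poisson cloud of intensity $\nu\lambda^{-d}$. We pick a ground state $\tilde\sigma$ for $\tilde\o$, and define $\sigma_x=\tilde\sigma_{\lambda x}$ for $x\in\o$. Then $\sigma_x=\sgn(x_d)$ outside $\lambda^{-1}\Lambda$, so that $\sigma$ is admissible. By Taylor's formula for $\mu\mapsto J(\mu z)$ at $\mu=\lambda$, and since $J^*\le C\kappa$,
\begin{equation}\label{2.2}
J(z)\le J(\lambda z)+(\lambda-1)J^*(\lambda z)+C(\lambda-1)^2\kappa(z).
\end{equation}
We apply (\ref{2.2}) to the broken pairs of $\sigma$ that meet $\lambda^{-1}\Lambda$. Their images are the broken pairs of $\tilde\sigma$ that meet $\Lambda$, to which Lemma \ref{L1.1} applies. Any other broken pair contributing to $H(\sigma)$ has a point in the shell $\Gamma=\Lambda\setminus\lambda^{-1}\Lambda$, and both of its spins are given by the boundary condition. Therefore
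\begin{equation}\label{2.3}
\begin{split}
\cE(\o)\le\ &\cE(\tilde\o)+C(\lambda-1)K_\Lambda(\tilde\o)+C(\lambda-1)^2\sum_{x\in\o\cap\Lambda}\ \sum_{y\in\o,\,y\ne x}\kappa(x-y)\\
&+\sum_{x\in\o\cap\Gamma}\ \sum_{y\in\o}J(x-y)\,1\{\sgn(x_d)\ne\sgn(y_d)\}.
\end{split}
\end{equation}
By (\ref{1.1}) and (\ref{0.1}), the expectation of the last term is at most
\[
\nu^2\int_\Gamma\int_{|z|\ge|x_d|}J(z)\,dz\,dx\le C\int_\Gamma(1+|x_d|)^{-2}dx\le C(\lambda-1)L^{d-1}.
\]
Indeed, the lateral part of $\Gamma$ has a horizontal section of measure at most $C(\lambda-1)L^{d-1}$. The rest of $\Gamma$ has volume at most $C(\lambda-1)L^d$ and satisfies $|x_d|\ge L/2$.

Now let $\psi=(1-\lambda^{-d})1_\Lambda$. A cloud with law $\IP_\psi$ is obtained from $\tilde\o$ by adding independent points outside $\Lambda$. Hence $\IE[\cE(\tilde\o)]\le\IE_\psi[\cE]$ by Lemma \ref{L1.2}. Taking expectations in (\ref{2.3}), and using (\ref{1.4}) and (\ref{1.9}), we get
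\[
(1-\lambda^{-d})\,\nu\int_\Lambda\IE[\bar\varrho_\psi D_x\cE]\,dx\le C(\lambda-1)L^{d-1}(\log L)^b+C(\lambda-1)^2L^d.
\]
We divide by $\lambda-1$ and let $\lambda$ decrease to $1$, with $L$ fixed. Since $\bar\varrho_\psi\to1$ and $D_x\cE\ge0$, Fatou's lemma gives (\ref{2.1}).
\end{proof}

\section{Displacing a diluted slab}

We next show that the mean ground state energy in a locally diluted cloud is semi-concave as a function of the height of the dilution. We then specialize to the dilutions produced by expanding a slab, and introduce the profile $a_t$ that the remaining sections estimate.

\begin{proposition}\label{P3.1}
Let $U=z_0+(-R,R)^d\subseteq\Lambda$ with $R\ge2$, and let $t>0$. Assume that $\psi$ is a dilution such that $\psi^s=\psi(\cdot-se_d)$ vanishes outside $U'=z_0+[-\frac34R,\frac34R]^d$ for all $|s|\le t$. Then
\begin{equation}\label{3.1}
\IE_{\psi^t}[\cE]+\IE_{\psi^{-t}}[\cE]-2\,\IE_\psi[\cE]\le Ct^2R^{d-3}(\log R)^b.
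\end{equation}
\end{proposition}

\begin{proof}
We fix a smooth function $q$ with compact support in $(-1,1)^d$, equal to $x_1$ near $[-\frac34,\frac34]^d$. We set $v_0=(\partial_1q)\,e_d-(\partial_dq)\,e_1$ and $v(x)=v_0((x-z_0)/R)$. The field $v$ is divergence free, vanishes outside $U$, and equals $e_d$ on $U'$. Its flow $\Phi_s$ preserves Lebesgue measure, maps $U$ onto $U$, and fixes all other points. For $|s|\le t$, it acts on $\{\psi\ne0\}$ as the translation by $se_d$. By the mapping theorem,
\begin{equation}\label{3.2}
\mbox{under $\IP_\psi$, the cloud $\Phi_s\o$ has law $\IP_{\psi^s}$, for $|s|\le t$.}
\end{equation}
The fields $v$ and $(v\cdot\nabla)v$ have Lipschitz constants at most $C/R$ and $C/R^2$. So $z(s)=\Phi_sx-\Phi_sy$ satisfies $|z'|\le C|z|/R$ and $|z''|\le C|z|/R^2$, whence
\begin{equation}\label{3.3}
\Big|\frac{d^2}{ds^2}J(z(s))\Big|\le CR^{-2}J^*(z(s)).
\end{equation}
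The left member vanishes when neither $x$ nor $y$ lies in $U$.

We fix $\o$. For admissible $\sigma$, let $H_\sigma(s)$ be the energy of the configuration on $\Phi_s\o$ with spin $\sigma_x$ at $\Phi_sx$. These are exactly the admissible configurations on $\Phi_s\o$. Therefore
\[
f(s):=\cE(\Phi_s\o)=\min_\sigma H_\sigma(s),
\]
a minimum over a finite set. Each $H_\sigma$ is of class $C^2$, because the differentiated series converge locally uniformly. By (\ref{3.3}) and Lemma \ref{L1.1},
\begin{equation}\label{3.4}
H_\sigma''(s)\le k(s):=CR^{-2}K_U(\Phi_s\o),\quad\mbox{whenever }H_\sigma(s)=f(s).
\end{equation}
The function $k$ is continuous. Let $k_2$ be a function with $k_2''=k$.

We claim that $f-k_2$ is concave. Otherwise, for some $\varepsilon>0$ and some affine function $l$, the function $f(s)-k_2(s)-\varepsilon s^2-l(s)$ has a local minimum at a point $s_0$. Choose $\sigma$ with $H_\sigma(s_0)=f(s_0)$. Since $H_\sigma\ge f$, the point $s_0$ remains a local minimum when $f$ is replaced by $H_\sigma$. But the second derivative at $s_0$ is then at most $-2\varepsilon$ by (\ref{3.4}), a contradiction.

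It follows that
\[
f(t)+f(-t)-2f(0)\le\int_{-t}^t(t-|s|)\,k(s)\,ds.
\]
We integrate with respect to $\IP_\psi$, and conclude with (\ref{3.2}) and (\ref{1.4}).
\end{proof}

Let $\theta(r)=(1-|r|)_+$. For a cube $Q\subseteq B$ of $\IR^{d-1}$ we define
\begin{equation}\label{3.5}
\varphi_{Q,t,h}(x)=1_Q(\bar x)\,\theta\Big(\frac{x_d-h}{t}\Big),\quad\mbox{so that}\quad\int\varphi_{Q,t,h}=t\,|Q|.
\end{equation}
With $\varphi=\varphi_{Q,t,h}$ and $0<u\le\frac12$, the map $x\mapsto(\bar x,\,x_d-u\int_h^{x_d}\varphi(\bar x,s)\,ds)$ is a bijection with Jacobian $1-u\varphi$. Its inverse stretches the slab vertically and sends $\IP$ to $\IP_{u\varphi}$. So $\IP_{u\varphi}$ is the law of the cloud after a gentle expansion of the slab.

For $F\in L^2(\IP)$, the gain from this expansion is, by (\ref{1.9}),
\begin{equation}\label{3.6}
g^F_{Q,t,u}(h):=\IE[F]-\IE_{u\varphi}[F]=u\,\nu\int\varphi(x)\,\IE[\bar\varrho_{u\varphi}D_xF]\,dx,\quad\varphi=\varphi_{Q,t,h}.
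\end{equation}
We use this notation for negative $u$ as well. For a function $f$ of the height we write
\[
\delta_tf(h)=2f(h)-f(h+t)-f(h-t).
\]
Denoting by $R$ the side-length of $Q$, we will only consider parameters such that
\begin{equation}\label{3.7}
Q=B\ \mbox{ or }\ R\le L/2,\qquad|h|\le L/2,\qquad1\le t\le R/8,\qquad|u|\le1/2.
\end{equation}
Proposition \ref{P3.1} then applies to $\psi=u\varphi_{Q,t,h}$. One takes $z_0=0$ if $Q=B$, and otherwise the point at height $h$ above the center of $Q$. We obtain
\begin{equation}\label{3.8}
\delta_t\,g^{\cE}_{Q,t,u}(h)\le Ct^2R^{d-3}(\log R)^b,\quad\mbox{under (\ref{3.7}).}
\end{equation}

Finally, for $|h|+t\le L$, the {\it profile} of $F$ at scale $t$ is
\begin{equation}\label{3.9}
a_t^F(h)=\frac{\nu}{tL^{d-1}}\int\varphi_{B,t,h}(x)\,\IE[D_xF]\,dx,\quad\mbox{and}\quad a_t=a_t^{\cE}.
\end{equation}
The identity $\theta(r/2)=\theta(r)+\frac12\theta(r-1)+\frac12\theta(r+1)$ shows that
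\begin{equation}\label{3.10}
4\,a^F_{2t}(h)=2a^F_t(h)+a^F_t(h+t)+a^F_t(h-t),\quad\mbox{that is,}\quad\delta_ta^F_t=4\,(a^F_t-a^F_{2t}).
\end{equation}
Since $\theta\ge\frac12$ on $[-\frac12,\frac12]$, Lemma \ref{L1.2} and Proposition \ref{P2.1} give
\begin{equation}\label{3.11}
L^{-(d-1)}\IE[W(S_h)]\le2\,a_1(h),\qquad0\le a_t(h)\le C(\log L)^b/t.
\end{equation}

\section{Deconcentration of the wall in dimension at most four}

We can now prove the main estimate. The expansion is chosen gentle enough for the density $\varrho$ to stay close to $1$. The gain (\ref{3.6}) then measures the profile, and (\ref{3.8}) compares $a_t$ with $a_{2t}$.

\begin{theorem}\label{T4.1}
Let $2\le d\le4$ and $\zeta=(5-d)/5$. For large $L$ and all $|h|\le L/2$,
\begin{equation}\label{4.1}
\IE[W(S_h)]\le CL^{d-1-\zeta}(\log L)^{b+1}.
\end{equation}
\end{theorem}

\begin{proof}
For $1\le t\le L/8$ we choose
\begin{equation}\label{4.2}
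u=(tL^{d-1})^{-1/2}(\log L)^{-2}.
\end{equation}
Let $h'\in\{h-t,h,h+t\}$ and $0\le r\le1$, and write $\varrho$ for the density (\ref{1.7}) attached to $ru\varphi_{B,t,h'}$. By Taylor's formula, $(1-a)^p-1+pa\le Cp^2a^2$ when $|p|\ge1$ and $0\le a\le1/(2|p|)$. So (\ref{1.8}) implies that for large $L$
\begin{equation}\label{4.3}
\IE[\varrho^{\,p}]\le\exp\{Cp^2u^2tL^{d-1}\}\le C,\quad\mbox{for }1\le|p|\le4(\log L)^2.
\end{equation}
By Markov's inequality with $p=\pm4(\log L)^2$, the event ${\cal N}=\{|\log\varrho|>1/\log L\}$ has probability at most $CL^{-4}$. Outside ${\cal N}$ one has $|\varrho-1|\le2/\log L$. Since $0\le D_x\cE\le\Sigma_x$, H\"older's inequality gives, for $x\in\Lambda$,
\begin{equation}\label{4.4}
\begin{split}
\big|\IE[\varrho\,D_x\cE]-m(x)\big|&\le\frac{2\,m(x)}{\log L}+\|\varrho-1\|_4\,\|\Sigma_x\|_4\,\IP[{\cal N}]^{1/2}\\
&\le\frac{2\,m(x)}{\log L}+CL^{-2}.
\end{split}
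\end{equation}
We integrate over $r$ and insert the result in (\ref{3.6}). This yields
\begin{equation}\label{4.5}
\Big|\frac{g^{\cE}_{B,t,u}(h')}{u\,tL^{d-1}}-a_t(h')\Big|\le\frac{2\,a_t(h')}{\log L}+CL^{-2}.
\end{equation}
We combine the three instances of (\ref{4.5}) with (\ref{3.8}), where $R=L$, and with both forms of (\ref{3.10}):
\[
4\big(a_t(h)-a_{2t}(h)\big)\le\frac{8\,a_{2t}(h)}{\log L}+CL^{-2}+\frac{Ct^2L^{d-3}(\log L)^b}{u\,tL^{d-1}}.
\]
By (\ref{4.2}), the last term equals $Ct^{3/2}L^{-5\zeta/2}(\log L)^{b+2}$. It dominates $L^{-2}$, because $5\zeta/2\le3/2$. We have shown that
\begin{equation}\label{4.6}
a_t(h)\le\Big(1+\frac2{\log L}\Big)\,a_{2t}(h)+Ct^{3/2}L^{-5\zeta/2}(\log L)^{b+2}.
\end{equation}

Let $T$ be the power of $2$ in $[L^\zeta/\log L,\,2L^\zeta/\log L)$. We apply (\ref{4.6}) with $t=1,2,4,\dots,T/2$. There are at most $\log_2L$ steps, so the product of the factors $1+2/\log L$ remains bounded. With the second bound in (\ref{3.11}) we find
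\[
a_1(h)\le\frac{C(\log L)^b}{T}+CT^{3/2}L^{-5\zeta/2}(\log L)^{b+2}\le CL^{-\zeta}(\log L)^{b+1}.
\]
The first bound in (\ref{3.11}) now gives (\ref{4.1}).
\end{proof}

\section{The marginal case}

When $d=5$, the cost $R^{d-3}$ in (\ref{3.8}) is of the same order as the fluctuation scale $R^{(d-1)/2}$, and (\ref{4.6}) gives no decay. We therefore expand more strongly, so that $\varrho$ is no longer close to $1$. We compensate by averaging over many horizontal scales, on which the densities are nearly uncorrelated. The same situation will arise for $d=3$ in Section 7, so we state the argument for a general $F$.

\begin{proposition}\label{P5.1}
Let $d\ge3$ and $C_1>0$. Assume that $F\in L^2(\IP)$ satisfies $\|D_xF\|_2\le C_1$ for $x\in\Lambda$, and
\begin{equation}\label{5.1}
\delta_t\,g^F_{Q,t,u}(h)\le C_1t^2R^{(d-1)/2},\quad\mbox{under (\ref{3.7}).}
\end{equation}
Then, for large $L$, $|h|\le L/2$, and any power of two $T\le L^{1/3}$,
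\begin{equation}\label{5.2}
|a^F_1(h)-a_T^F(h)|\le CT^{3/2}(\log\log L)^{-1/2},
\end{equation}
where $C$ also depends on $C_1$.
\end{proposition}

\begin{proof}
Let $1\le t\le L^{1/3}$. We set $N=\lfloor\frac12\log_2L\rfloor$, and define $A>0$ by $\nu A^2=\frac12\log N$. We fix a sign $\varsigma\in\{-1,1\}$, and put
\[
R_j=2^{-j}L,\qquad u_j=\varsigma A\,(tR_j^{d-1})^{-1/2},\qquad1\le j\le N.
\]
We partition $B$ into cubes of side-length $R_j$, and denote by $Q_j(x)$ the one that contains $\bar x$. These partitions are nested. Since $\sqrt L\le R_j\le L/2$, condition (\ref{3.7}) holds for large $L$. For $h'\in\{h-t,h,h+t\}$ and $\bar x\in B$ we write
\[
\psi_j=u_j\,\varphi_{Q_j(x),t,h'},\qquad\xi_j=\xi_j^{x,h'}=\bar\varrho_{\psi_j}-1.
\]
By (\ref{3.6}) and (\ref{3.9}), summing over the cubes $Q$ of the $j$-th partition,
\begin{equation}\label{5.3}
\sum_Q\frac{g^F_{Q,t,u_j}(h')}{u_j\,tL^{d-1}}=a_t^F(h')+\frac{\nu}{tL^{d-1}}\int\varphi_{B,t,h'}(x)\,\IE[\xi_j^{x,h'}D_xF]\,dx.
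\end{equation}
There are $(L/R_j)^{d-1}$ such cubes. By (\ref{5.1}), if we apply $\varsigma\delta_t$ to the left member of (\ref{5.3}) and evaluate at $h$, the result is at most
\begin{equation}\label{5.4}
\Big(\frac L{R_j}\Big)^{d-1}\frac{C_1t^2R_j^{(d-1)/2}}{|u_j|\,tL^{d-1}}=\frac{C_1t^{3/2}}{A}.
\end{equation}

We now show that the last term in (\ref{5.3}) is small on average over $j$. For $i\le j$ one has $Q_j(x)\subseteq Q_i(x)$, and hence
\[
0\le\int\psi_i\psi_j\le A^2(R_j/R_i)^{(d-1)/2}\le A^2\,2^{-(j-i)}.
\]
We use (\ref{1.8}), together with $e^{\lambda a}-1\le\lambda e^a$ for $0\le\lambda\le1$ and $a\ge0$. This gives
\[
0\le\IE[\xi_i\xi_j]\le2^{-|i-j|}e^{\nu A^2}=2^{-|i-j|}N^{1/2}.
\]
By the Cauchy-Schwarz inequality, for every $x\in\Lambda$ with $\bar x\in B$,
\begin{equation}\label{5.5}
\Big|\frac1N\sum_{j=1}^N\IE[\xi_jD_xF]\Big|\le\frac{C_1}N\Big(\sum_{i,j=1}^N\IE[\xi_i\xi_j]\Big)^{1/2}\le CN^{-1/4}.
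\end{equation}
Averaging (\ref{5.3}) over $j$ and using (\ref{5.4}), (\ref{5.5}), we obtain
\[
\varsigma\,\delta_ta_t^F(h)\le C_1t^{3/2}/A+CN^{-1/4}\le Ct^{3/2}(\log\log L)^{-1/2}.
\]
This holds for both signs $\varsigma$. By (\ref{3.10}), the same bound holds for $|a_t^F(h)-a_{2t}^F(h)|$. Summing over $t=1,2,\dots,T/2$ proves (\ref{5.2}).
\end{proof}

\begin{theorem}\label{T5.2}
Let $d=5$ and $b=0$. For large $L$ and all $|h|\le L/2$,
\begin{equation}\label{5.6}
\IE[W(S_h)]\le CL^4(\log\log L)^{-1/5}.
\end{equation}
\end{theorem}

\begin{proof}
By Lemma \ref{L1.2} and (\ref{3.8}), Proposition \ref{P5.1} applies to $F=\cE$. With (\ref{3.11}) it gives
\[
a_1(h)\le C/T+CT^{3/2}(\log\log L)^{-1/2}.
\]
We choose a power of two $T$ of order $(\log\log L)^{1/5}$, and use (\ref{3.11}) again.
\end{proof}

\section{Roughness}

To turn the slab estimates into (\ref{0.6}), we need to know that the wall has a substantial size. This fails if the graph of positive couplings is too sparse. We therefore assume in this section that
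\begin{equation}\label{6.1}
\mbox{for some $r>0$,}\quad e^{-\nu r^d}\le10^{-3}\quad\mbox{and}\quad j_0:=\min\{J(z);\,|z|\le r\sqrt{d+3}\,\}>0.
\end{equation}
This holds for every $\nu$ if $J$ is positive everywhere, and for large $\nu$ if $J(0)>0$. The next lemma is a standard Peierls estimate.

\begin{lemma}\label{L6.1}
With probability tending to $1$ as $L\to\infty$, every admissible $\sigma$ satisfies $W_\sigma(B\times\IR)\ge cL^{d-1}$.
\end{lemma}

\begin{proof}
We call {\it cells} the cubes $r(k+[0,1)^d)$, $k\in\IZ^d$, and select a point of $\o$ in each cell that contains one. Let $I$ be the set of integers $i$ with $[ri,r(i+1))\subseteq[-\frac L2,\frac L2)$. We set $n=|I|\ge L/r-2$ and $M=\lceil L/r\rceil+1$. A {\it sheet} is the planar array of cells with $k_1\in I$ and $|k_d|\le M$, for fixed $k_2,\dots,k_{d-1}\in I$. There are $n^{d-2}$ sheets.

Consider the self-avoiding paths of $n$ cells in a sheet that start in its first column, diagonal steps being allowed. There are at most $(2M+1)8^n$ of them in each sheet. The probability that one of these paths, in some sheet, contains at least $n/2$ empty cells is at most
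\[
n^{d-2}(2M+1)\,8^n\,2^n\,10^{-3n/2},
\]
which tends to $0$. We work on the complement of this event.

Let $\sigma$ be admissible. We mark a non-empty cell if it shares a face with a non-empty cell of the same sheet whose selected point has the opposite spin. The spins in the top row of a sheet equal $1$, and those in the bottom row equal $-1$. So every nearest neighbor path between these rows visits an empty or a marked cell. By planar duality, there is a self-avoiding path of empty or marked cells, with diagonal steps allowed, from the first to the last column. Among its first $n$ cells, at least $n/2$ are marked.

Two points in cells sharing a face are within distance $r\sqrt{d+3}$. So each marked cell contributes at least $j_0$ to $W_\sigma(B\times\IR)$. Summing over the sheets gives $W_\sigma(B\times\IR)\ge j_0n^{d-1}/2$.
\end{proof}

\begin{theorem}\label{T6.2}
Assume (\ref{6.1}), and let $h_L\ge1$ satisfy
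\[
\begin{array}{ll}
h_L=o\big(L^{(5-d)/5}(\log L)^{-b-1}\big),&\mbox{if }2\le d\le4,\\[0.5ex]
h_L=o\big((\log\log L)^{1/5}\big),&\mbox{if $d=5$ and $b=0$.}
\end{array}
\]
Then, for every $\varepsilon>0$, with probability tending to $1$ as $L\to\infty$, all ground states satisfy
\begin{equation}\label{6.2}
W_\sigma(B\times[-h_L,h_L])<\varepsilon\,W_\sigma(B\times\IR).
\end{equation}
\end{theorem}

\begin{proof}
We cover $B\times[-h_L,h_L]$ by at most $3h_L$ slabs $S_h$ with $|h|\le h_L$. By Theorem \ref{T4.1} or Theorem \ref{T5.2}, the expectation of $W(B\times[-h_L,h_L])$ is $o(L^{d-1})$. The claim follows from Markov's inequality and Lemma \ref{L6.1}.
\end{proof}

\section{Positive temperature in dimension three}

At positive temperature there are broken pairs throughout the box. Displacing a diluted slab then costs $R^{d-2}$ rather than $R^{d-3}$, and $d=3$ becomes marginal. In this section $d=3$, and the inverse temperature $\beta\in(0,\infty)$ and the intensities $0<\nu_1<\nu_2$ are fixed. Constants may depend on them. We write $\IE^\nu$ when the intensity varies.

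Let $\langle\cdot\rangle^{\pm}$ be the Gibbs average with weights $e^{-\beta H}$ on admissible configurations, and let $F^\pm$ be minus the logarithm of the partition function. We define $\langle\cdot\rangle^+$ and $F^+$ in the same way, with all spins outside $\Lambda$ equal to $1$. We set $G=F^\pm-F^+$.

We use the following correlation inequality, see \cite{Le}. Consider two finite Ising systems with the same non-negative pair couplings, and with external fields $\eta$ and $\eta'$ such that $|\eta'_x|\le\eta_x$ for all $x$. Then the expectation of any product of spins in the first system is at least the absolute value of its expectation in the second. In our setting this gives, for arbitrary non-negative couplings,
\begin{equation}\label{7.1}
p_{xy}:=\langle1\{\sigma_x\ne\sigma_y\}\rangle^\pm-\langle1\{\sigma_x\ne\sigma_y\}\rangle^+\ge0.
\end{equation}
The analogue of (\ref{0.4}) is the excess energy
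\[
W^\beta(A)=\sum_{x\in\o\cap A}w(x,\o),\quad\mbox{where}\quad w(x,\o)=\sum_{y\in\o}J(x-y)\,p_{xy}.
\]
For the pure model on $\IZ^3$ at low temperature, the corresponding quantity is of order $L^2$ in the slab occupied by the rigid interface.

\begin{theorem}\label{T7.1}
For large $L$ and all $|h|\le L/2$,
\begin{equation}\label{7.2}
\int_{\nu_1}^{\nu_2}\IE^\nu[W^\beta(S_h)]\,d\nu\le CL^2(\log\log L)^{-1/10}.
\end{equation}
\end{theorem}

\begin{proof}
We begin with the counterpart of Lemma \ref{L1.2}. The derivative of $G$ in the coupling of a pair $\{x,y\}$ meeting $\Lambda$ is $\beta p_{xy}\ge0$. Deleting a point has the same effect on $G$ as setting its couplings to zero. So $G$ is non-negative and non-decreasing in $\o$.

For $x\in\Lambda$, let $\Psi(r)$ be the value of $G$ for $\o\cup\{x\}$ when the couplings at $x$ are multiplied by $r\in[0,1]$. Then
\[
\Psi(1)-\Psi(0)=D_xG,\qquad\Psi'\ge0,\qquad\Psi'(1)=\beta\,w(x,\o\cup\{x\}).
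\]
Moreover $|\Psi''|\le\beta^2\Sigma_x^2$, since $\Psi''$ is the difference of two variances of a variable with values in $[0,\beta\Sigma_x]$. Integrating $\Psi'$ over $[1-\varepsilon,1]$, with $0<\varepsilon\le1$, we get
\[
\beta\,w(x,\o\cup\{x\})\le\varepsilon^{-1}D_xG+\varepsilon\beta^2\Sigma_x^2.
\]
By (\ref{1.1}) and (\ref{3.9}), it follows that
\begin{equation}\label{7.3}
L^{-2}\,\IE^\nu[W^\beta(S_h)]\le C\big(\varepsilon^{-1}a_1^G(h)+\varepsilon\big).
\end{equation}

We next bound the total insertion cost. A change of boundary condition modifies the energy by at most $\sum_{x\in\o\cap\Lambda}\sum_{y\in\o\setminus\Lambda}J(x-y)$, so $\IE^{\nu_2}[G]\le CL^2$. The function $\nu\mapsto\IE^\nu[G]$ is non-decreasing. Diluting the cloud everywhere lowers the mean of $G$ at least as much as diluting it in $\Lambda$ only. By (\ref{1.9}) with $\psi=u1_\Lambda$ and $u\downarrow0$, the derivative of this function is therefore at least $\int_\Lambda\IE^\nu[D_xG]\,dx$, wherever it exists. Hence
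\begin{equation}\label{7.4}
\int_{\nu_1}^{\nu_2}a_T^G(h)\,d\nu\le\frac{\nu_2}{TL^2}\int_{\nu_1}^{\nu_2}\int_\Lambda\IE^\nu[D_xG]\,dx\,d\nu\le\frac CT,\quad\mbox{for }1\le T\le L/2.
\end{equation}

We now check that Proposition \ref{P5.1} applies to both $F=F^\pm$ and $F=F^+$. These variables are square integrable, and $|D_xF|\le\log2+\beta\Sigma_x$. In the notation of the proof of Proposition \ref{P3.1}, we have $F(\Phi_s\o)=-\log\sum_\sigma e^{-\beta H_\sigma(s)}$. Its second derivative in $s$ is the Gibbs average of $\beta H''_\sigma(s)$ minus a variance. By (\ref{3.3}) and $J^*\le C\kappa$, this is at most
\[
CR^{-2}\sum_{x\in(\Phi_s\o)\cap U}\ \sum_{y\in\Phi_s\o,\,y\ne x}\kappa(x-y),
\]
whose $\IP_\psi$-expectation is at most $CR$. We integrate twice in $s$ and use (\ref{3.2}). This gives (\ref{5.1}), because $(d-1)/2=1$.

Since $a_t^G=a_t^{F^\pm}-a_t^{F^+}$, the bounds (\ref{5.2}) and (\ref{7.4}) yield, for powers of two $T\le L^{1/3}$,
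\[
\int_{\nu_1}^{\nu_2}a_1^G(h)\,d\nu\le C/T+CT^{3/2}(\log\log L)^{-1/2}.
\]
We take $T$ of order $(\log\log L)^{1/5}$, and then $\varepsilon=(\log\log L)^{-1/10}$ in (\ref{7.3}). This proves (\ref{7.2}).
\end{proof}

\begin{remark}
1) The flow in Proposition \ref{P3.1} has no counterpart on $\IZ^d$. Our results do not decide whether the wall of the random-bond model on $\IZ^3$ has power-law roughness. In dimensions four and five, Theorem \ref{T6.2} and \cite{BGP} show that lattice and amorphous ferromagnets really behave differently.

\medskip\noindent
2) We prove no upper bound on the height of the wall, and the exponent $(5-d)/5$ is not expected to be exact. For $d=2$, the predicted value is $2/3$, whereas Theorem \ref{T6.2} gives $3/5$.

\medskip\noindent
3) One expects power-law roughness in dimension three throughout the ordered phase, for each intensity. Theorem \ref{T7.1} is weaker in both respects. To reach a power law by the present method, one would have to show that the bulk contributions to the displacement cost cancel between $F^\pm$ and $F^+$. \hfill$\square$
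\end{remark}

\end{document}
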